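\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}

\title[Non-commutative moduli and existence of stable sheaves]{Non-commutative moduli spaces and the existence of stable sheaves on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
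We show that the moduli stacks of semistable representations of any acyclic quiver with rational relations are moduli stacks of semistable sheaves on a smooth projective surface. The identification holds for the whole stacks, for all dimension vectors at once, and over non-commutative bases. In particular, every finitely presented $\Q$-algebra is an affine chart of a non-commutative moduli space of vector bundles. We then construct a polarized surface on which no algorithm decides whether a stable sheaf with given total slope and discriminant exists. Thus the Dr\'ezet--Le Potier classification has no effective analogue for arbitrary surfaces.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $(X,H)$ be a smooth polarized projective surface over $\C$. For $v\in H^{2*}(X,\Q)$ of positive rank, let $\fM_X(v)$ be the stack of $\mu$-semistable torsion free sheaves with Chern character $v$. The deformations of a stable sheaf $F$ over non-commutative Artin algebras have a pro-representable hull $R_F^{\rm nc}$. For a primitive Hilbert polynomial, Toda~\cite{Tod} proved that these algebras are the completions of a quasi NC structure on the moduli space. This is a system of local thickenings in the sense of Kapranov~\cite{Kap} which are isomorphic on overlaps. For certain smooth moduli spaces, Dyer--Polishchuk~\cite{DP} glued such thickenings to an algebroid.

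Kapranov's thickenings are meant to be formal neighborhoods of the commutative points in a larger non-commutative space, which also has points with values in matrix algebras (cf.~\cite{KR}). For moduli of sheaves, the $n\times n$ matrix points are the sheaves with Chern character $nv$. So the larger space is recorded by the stacks $\fM_X(nv)$, $n\ge1$, together with the direct sum operation. The algebra $R_F^{\rm nc}$ describes it only near the points $F^{\oplus n}$. We leave aside the gluing problem of~\cite[Problem~1.1]{Tod}, and study two basic questions on the larger space.

\begin{problem}\label{problem}
\emph{(i)} Which non-commutative spaces arise in this way?

\emph{(ii)} Can one decide whether such a space has a point? That is, can one decide whether some multiple of $v$ is the Chern character of a (semi)stable sheaf?
\end{problem}

\subsection{Non-commutative moduli spaces in all ranks}
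Let $Q$ be a finite quiver without oriented cycles. Let $I$ be an ideal of the path algebra $\Q Q$ contained in the arrow ideal, and let $\theta\in\Z^{Q_0}$. The slope of a non-zero complex representation $M$ is
\[
\mu(M)=\theta(M)/\dim M,\qquad \theta(M)=\sum_{u\in Q_0}\theta_u\dim M_u .
\]
Let $\fM_Q(\gamma)$ be the stack of semistable representations of $(Q,I)$ with dimension vector $\gamma$ (cf.~\cite{Kin}).

\begin{thm}\emph{(Theorem~\ref{thm:univ})}\label{intro:univ}
For any $(Q,I,\theta)$, there exist a smooth polarized projective surface $(X,H)$ and an injective homomorphism $v\colon\Z^{Q_0}\to H^{2*}(X,\Q)$ such that
\[
\fM_Q(\gamma)\cong\fM_X(v(\gamma))
\]
for every dimension vector $\gamma\neq0$. These isomorphisms preserve direct sums and non-commutative deformations. Every sheaf on the right is locally free, and stable representations correspond to $\mu$-stable bundles.
\end{thm}

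\begin{cor}\emph{(Subsection~\ref{subsec:alg})}\label{intro:alg}
Let $B$ be a finitely presented $\Q$-algebra, and put $B_\C=B\otimes\C$. There exist $(X,H)$ and $v$ such that, for every $n\ge1$, the stack of $n$-dimensional $B_\C$-modules is an open substack of $\fM_X(nv)$. Simple modules correspond to $\mu$-stable bundles. If $F$ corresponds to a character of $B_\C$, then $R_F^{\rm nc}$ is the completion of $B_\C^{\rm op}$ at this character.
\end{cor}

The functor of \'Alvarez-C\'onsul--King~\cite{ACK}, on which~\cite{Tod} builds, goes from sheaves to quiver representations. In the direction of Theorem~\ref{intro:univ}, Vakil~\cite{Vak} realized all singularity types over $\Z$ in moduli of stable sheaves, and Payne~\cite{Pay} did so for toric vector bundles. Orlov~\cite{Orl} realized quiver algebras by exceptional collections. The main point of Theorem~\ref{intro:univ} is that there are \emph{no other} semistable sheaves with the given invariants, however large the rank is.

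\subsection{The existence problem}
The ray of the Chern character of $F$ is determined by the total slope and the discriminant
\[
\nu(F)=\frac{c_1(F)}{\rk F},\qquad \Delta(F)=\frac12\nu(F)^2-\frac{\ch_2(F)}{\rk F}.
\]
So Problem~\ref{problem} (ii) asks which pairs $(\nu,\Delta)$ are realized by (semi)stable sheaves. On $\PP^2$, this is answered by the theorem of Dr\'ezet--Le Potier~\cite{DLP}. Classifications are also known for a few other surfaces, including the quadric~\cite{Rud} and K3 and abelian surfaces (cf.~\cite{Yos}). For Hirzebruch surfaces, Coskun--Huizenga~\cite{CH} gave an algorithm for the existence of semistable sheaves with a given Chern character, and computed the sharp Bogomolov bound to arbitrary precision. We refer to~\cite{CH} for the history of the problem.

Our main result is that Problem~\ref{problem} (ii) has a negative answer, even on one fixed polarized surface.

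\begin{thm}\emph{(Subsection~\ref{subsec:end})}\label{intro:main}
Let $\Omega$ be a recursively enumerable set of positive integers. There exist a smooth polarized projective surface $(X,H)$ and classes $v',v''\in H^{2*}(X,\Q)$ such that, for each $n\ge1$, the class $v_n=nv'+v''$ has positive rank and satisfies the following.
\begin{enumerate}
\item If $n\in\Omega$, some positive multiple of $v_n$ is the Chern character of a $\mu$-stable vector bundle.
\item If $n\notin\Omega$, no positive multiple of $v_n$ is the Chern character of a Gieseker semistable sheaf.
\end{enumerate}
\end{thm}

\begin{cor}\label{intro:cor}
There is a smooth polarized projective surface on which no algorithm decides, given $(\nu,\Delta)$, whether there is a $\mu$-stable bundle with these invariants. The same holds for Gieseker stable and for Gieseker semistable sheaves. On this surface, the least integer $j\ge1$ such that $jv_n$ is realized by a $\mu$-stable bundle, when it exists, is not bounded by any computable function of $n$.
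\end{cor}

On curves the existence problem has a classical solution, so dimension two is the least possible. Our surfaces are of general type and have large Picard number. We do not know whether Corollary~\ref{intro:cor} also holds for $\mu$-semistable sheaves.

\subsection{Idea of the proof}
The surface is an iterated double cover of $\PP^1\times\PP^1$, fibered over $\PP^1$. One fiber has the edge graph of a large cube as its dual graph. We prove a strengthened Bogomolov inequality, valid in all ranks, whose extremal sheaves are extensions of certain line bundles supported on fibers. The proof combines a descent argument for double covers with an induction on the rank by wall-crossing, as in~\cite{BMS}, \cite{Li}. Extremal semistable sheaves turn out to be vector spaces with a system of subspaces, much as in Klyachko's description of toric bundles~\cite{Kly}. Von Staudt's constructions then encode any quiver with relations.

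For Theorem~\ref{intro:main}, we use stability to force a representation to carry commuting operators, whose eigenvalues are invisible in the dimension vector. The arrows translate the eigenvalues by $\Z^k$, and a stable representation exists exactly when an orbit meets a given subvariety. Poonen~\cite{Poo} used orbits in this way for an undecidability result on automorphisms. Subspace arrangements in arbitrary multiples are known to give undecidable problems by K\"uhne--Yashfe~\cite{KY}. Their problem involves open conditions. Moduli of semistable objects are proper, so we must also control all degenerate solutions.

\subsection{Plan of the paper}
Section~\ref{sec:BG} contains the construction of the surfaces and the inequality. The extremal sheaves are classified in Section~\ref{sec:sub}. Theorem~\ref{intro:univ} is proved in Section~\ref{sec:quiver}, and Theorem~\ref{intro:main} in Section~\ref{sec:undec}. Section~\ref{sec:ex} gives examples, including Corollary~\ref{intro:alg}.

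\subsection{Notation and convention}
A \emph{test algebra} $\Lambda$ is either a finitely generated commutative $\C$-algebra, or a finite dimensional local $\C$-algebra which need not be commutative. A \emph{fiber} is a base change along a homomorphism $\Lambda\to\C$. A family of sheaves is a coherent left $\oO_X\otimes\Lambda$-module flat over $\Lambda$. A family of representations consists of finitely generated projective left $\Lambda$-modules. We regard our moduli stacks as defined on all test algebras, and equivalences are natural in $\Lambda$. A map of finitely generated projective modules which is injective (resp.~bijective) on fibers is split injective (resp.~bijective).

We abbreviate Harder--Narasimhan to HN. We use two standard facts on surfaces. A $\mu$-semistable sheaf satisfies $\Delta\ge0$~\cite[Theorem~3.4.1]{HL}, and $\mu$-semistability is preserved by finite pull-back~\cite[Lemma~3.2.2]{HL}.

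\section{A sharp Bogomolov inequality}\label{sec:BG}

\subsection{Quivers in cubes}
Let $\Gamma$ be a finite quiver without oriented cycles, with multiple arrows allowed. Let $i_p$ and $o_p$ be the numbers of arrows entering and leaving $p\in\Gamma_0$. We fix integers
\begin{equation}\label{weights}
w_p>2(i_p+o_p),\qquad p\in\Gamma_0,
\end{equation}
and put $w=\sum_pw_p$. A subset $J\subset\Gamma_0$ is \emph{closed} if every arrow starting in $J$ ends in $J$. Let $J_p$ be the smallest closed subset containing $p$.

Choose sets $\II_p$ with $w_p-1-i_p-2o_p$ elements, and put
\[
\II=\Gamma_0\sqcup\Gamma_1\sqcup\bigsqcup_p\II_p\sqcup\{*\}=\{1,\dots,m\},\qquad h=2^m.
\]
The \emph{cube} is the graph whose vertices are the subsets of $\II$, two subsets being adjacent if they differ by one element. We give the mark $p$ to the following $w_p$ vertices:
\begin{itemize}
\item $\{p\}$, and $\{p,k\}$ for $k\in\II_p$;
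\item $\{p,a\}$ for each arrow $a$ entering or leaving $p$;
\item $\{p,a,p'\}$ for each arrow $a\colon p\to p'$.
\end{itemize}
The vertices marked $p$ form a tree. The edges joining different marks are those from $\{p,a,p'\}$ to $\{p',a\}$, one for each arrow $a\colon p\to p'$. All subsets containing $*$ are unmarked. Hence $w<h$, every marked vertex has an unmarked neighbor, and every set of vertices containing all the unmarked ones is connected.

We orient the edge of $a\colon p\to p'$ from the mark $p$ to the mark $p'$. We orient each edge between an unmarked and a marked vertex towards the marked one. The other edges are left unoriented.

\subsection{Construction of the surface}
Let $Y_0=\PP^1\times\PP^1$, with affine coordinates $(x,t)$. Let $\fs$ and $\ff$ be the classes of $\{x=0\}$ and $\{t=0\}$. Put $H=\fs+N\ff$, where $N\ge1$ will be fixed below. For $1\le i\le m$, take
\[
b_i=(x-i)^2+t\,b_i'(x,t)\in H^0(Y_0,\oO(2H))
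\]
with $b_i'$ general. The linear system spanned by such sections has the single base point $(i,0)$. At this point the curve $b_i=0$ is smooth, and $b_j\neq0$ for $j\ne i$. By Bertini's theorem, the curves $b_i=0$ are smooth and their union has normal crossings. So the successive double covers
\[
X=Y_m\to Y_{m-1}\to\dots\to Y_0,\qquad Y_i\colon\ y_i^2=b_i,
\]
are smooth. We write $H,\fs,\ff$ also for the pull-backs. On $X$, the class $H$ is ample, $H\cdot\ff=h$ and $H^2=2Nh$.

Let $f\colon X\to\PP^1$ be given by $t$, with fibers $X_t$ and generic fiber $X_\eta$. The push-forward of $\oO_X$ to $Y_0$ is $\bigoplus_{\sigma\subset\II}\oO(-|\sigma|H)$. Hence the fibers are connected, and $R^1f_*\oO_X$ is a sum of line bundles of degree at most $-2N$. The fibers are reduced, since they are flat and generically \'etale over a line.

The fiber $X_0$ is the union of the curves $C_\sigma\cong\PP^1$, $\sigma\subset\II$, given by $y_i=x-i$ for $i\in\sigma$ and $y_i=-(x-i)$ for $i\notin\sigma$. It is nodal, and its dual graph is the cube. We have
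\[
H\cdot C_\sigma=1,\qquad K_X\cdot C_\sigma=m-2,\qquad
\Big(\sum n_\sigma C_\sigma\Big)^2=-\sum_{\rm edges}(n_\sigma-n_{\sigma'})^2 .
\]
So there is a unique $\Q$-divisor $Z$ supported on $X_0$ with
\[
Z\cdot\sum n_\sigma C_\sigma=\sum_{\sigma\to\sigma'}(n_{\sigma'}-n_\sigma),\qquad Z\cdot H=0,
\]
where the sum is over the oriented edges. The number $Z^2$ does not depend on $N$. We now fix $N$ so that
\begin{equation}\label{N}
N\ge h,\qquad -Z^2\le100^{-m-1}\cdot 2Nh.
\end{equation}

Let $D_p$ be the sum of the $C_\sigma$ marked $p$. Put $D_J=\sum_{p\in J}D_p$ and $D=D_{\Gamma_0}$. The classes $D_p$ and $\ff$ are linearly independent, since the intersection form on $X_0$ has kernel spanned by $X_0$.

\begin{lem}\label{lem:line}
Let $W$ be a divisor supported on fibers of $f$. Then $-W^2-W\cdot Z\ge0$. Equality holds if and only if $\oO(W)\cong\oO(D_J+k\ff)$ for a closed set $J$ and $k\in\Z$.
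\end{lem}
\begin{proof}
Write $W=\sum n_\sigma C_\sigma+W'$ with $W'$ disjoint from $X_0$. Then
\[
-W^2-W\cdot Z=-W'^2+\sum_{\rm unoriented}(n_{\sigma'}-n_\sigma)^2+\sum_{\sigma\to\sigma'}(n_{\sigma'}-n_\sigma)(n_{\sigma'}-n_\sigma-1).
\]
All terms are non-negative. By Zariski's lemma and reducedness, the first vanishes exactly when $W'$ is an integral combination of fibers. The others vanish exactly when, after subtracting a constant, $n_\sigma$ is zero on unmarked vertices, depends only on the mark, takes values in $\{0,1\}$, and does not decrease along arrows.
\end{proof}

\begin{lem}\label{lem:coh}
Let $J$ be closed, let $A=\emptyset$ or $A=J_p$, and put $L=\oO(D_J-D_A)$. Then $f_*L\cong\oO$ if $A\subset J$, and $f_*L\cong\oO(-1)$ otherwise. Moreover
\[
H^1(X,L)=0,\qquad H^1(X,\oO(D_J-\ff))=0.
\]
\end{lem}
\begin{proof}
Put $E=D_{J\setminus A}$, $E'=D_{A\setminus J}$ and $E''=X_0-E-E'$, so that $L=\oO(E-E')$. The local sections of $f_*L$ are functions of $t$, and comparing orders along $X_0$ gives the first assertion.

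Since $A$ and $J$ are closed, $E$ and $E'$ are disjoint. The curve $E'$ is empty or connected, because a path from $p$ to an element of $J_p\setminus J$ avoids $J$. The curve $E''$ is connected and meets every component of $E+E'$.

We claim that $h^0(X_0,L)\le1$. A section vanishes on $E$, as $L$ has negative degree on each component of $E$. So it is a section of $\oO_{E'+E''}(-E')$. If $E'=0$, the claim follows. Otherwise the section also vanishes on $E''$, so it is a section of $\oO_{E'}(-E'-E'')\cong\oO_{E'}$. This proves the claim.

Thus $h^0(X_t,L)=1$ for all $t$, and $R^1f_*L$ is locally free. The inclusion $L\subset\oO(X_0)$ embeds it into $R^1f_*\oO_X\otimes\oO(1)$, which has no sections. Both vanishings now follow from the Leray spectral sequence.
\end{proof}

\subsection{Sections on the generic fiber}
Fix $\beta\in\Q\ff$, and put $\ch^\beta=e^{-\beta}\ch$. For a non-zero torsion free sheaf $G$ on $Y_j$, we define
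\[
s(G)=\frac{H\cdot\ch_1^\beta(G)}{H^2\rk G},\qquad e(G)=\frac{-2\ch_2^\beta(G)}{H^2\rk G},
\]
with intersection numbers taken on $Y_j$. If $G$ is $\mu$-semistable, the Bogomolov inequality and the Hodge index theorem give
\begin{equation}\label{BG}
e(G)\ge-(\nu(G)-\beta)^2/H^2\ge-s(G)^2.
\end{equation}
We call $G$ \emph{$\epsilon$-small} if $e(G)\le\epsilon$ and all its HN factors satisfy $|s|\le\epsilon$.

\begin{lem}\label{lem:descent}
Let $\pi\colon Y_j\to Y_{j-1}$ be the double cover, and let $0<\epsilon\le1/100$. If $F$ is $\epsilon$-small, then $\pi_*F$ has a $100\epsilon$-small subsheaf.
\end{lem}
\begin{proof}
Put $G=\pi_*F$. The relative Todd class of $\pi$ is $(1+e^{-H})/2$, so Riemann--Roch gives
\[
s(G)=s(F)-\tfrac12,\qquad e(G)-s(G)=e(F).
\]
Let $G_1,\dots,G_l$ be the HN factors of $G$, with invariants $s_i,e_i$, and put $p_i=\rk G_i/\rk G$. Adjunction gives non-zero maps $\pi^*G_1\to F$ and $F\to\pi^!G_l=\pi^*G_l(H)$. Hence $-1-\epsilon\le s_i\le\epsilon$. By (\ref{BG}), the numbers $q_i=e_i-s_i+2\epsilon$ satisfy
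\[
q_i\ge2\epsilon-s_i(1+s_i)\ge0,\qquad \sum p_iq_i=e(F)+2\epsilon\le3\epsilon.
\]

We regard the $p_i$ as masses. Since $\sum p_is_i\ge-\frac12-\epsilon$, the factors with $s_i<-\frac23$ have total mass at most $\frac34+3\epsilon$. The factors with $-\frac23\le s_i<-100\epsilon$ have $q_i\ge100\epsilon/3$, so their total mass is at most $9/100$. The remaining factors form a step $G'$ of the HN filtration, of mass $p\ge13/100$. Finally
\[
p\,e(G')=\sum_{s_i\ge-100\epsilon}p_i(q_i+s_i-2\epsilon)\le3\epsilon,
\]
so $G'$ is $100\epsilon$-small.
\end{proof}

\begin{prop}\label{prop:section}
If a sheaf $F$ on $X$ is $100^{-m-1}$-small for some $\beta\in\Q\ff$, then $H^0(X_\eta,F_\eta)\ne0$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:descent}, the push-forward of $F$ to $Y_0$ has a $\frac1{100}$-small subsheaf $G$. Let $G_i$ be its HN factors, and define $p_i,s_i,e_i$ as above. Put $a_i=\nu(G_i)\cdot\ff$. On $Y_0$ we have
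\[
(\nu(G_i)-\beta)^2/H^2=s_i^2-(a_i-s_i)^2.
\]
So (\ref{BG}) gives $\sum p_i(a_i-s_i)^2\le e(G)+\sum p_is_i^2<1/25$. It follows that
\[
\nu(G)\cdot\ff=\sum p_ia_i>-\tfrac15-\tfrac1{100}>-1.
\]
A vector bundle of slope greater than $-1$ on $\PP^1_{\C(t)}$ has a non-zero section.
\end{proof}

\subsection{The inequality}
For a torsion free sheaf $F$ of rank $r>0$ on $X$, we define
\[
q(F)=-\ch_2(F)+\frac{(c_1(F)\cdot\ff)(c_1(F)\cdot H)}{hr}-\frac12c_1(F)\cdot Z.
\]
For $\tau\in[0,1]$, put $H_\tau=(1-\tau)H+\tau\ff$. Slope (semi)stability for $H_1=\ff$ means (semi)stability of $F_\eta$.

\begin{thm}\label{thm:BG}
Suppose that $F$ is slope semistable for some $H_\tau$. Then $q(F)\ge0$. If $q(F)=0$, then $F$ is an iterated extension of line bundles $\oO(D_J+k\ff)$ with $J$ closed.
\end{thm}
\begin{proof}
We use induction on $r$. For $r>1$, put
\[
\phi(\tau)=\sup\{(\nu(F')-\nu(F))\cdot H_\tau : F'\subset F,\ 0<\rk F'<r\}.
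\]
The pairs $(\nu(F')\cdot H,\nu(F')\cdot\ff)$ lie in $\frac1{r!}\Z^2$ and are bounded above. So they are dominated coordinatewise by finitely many of them. Hence $\phi$ is continuous, and the supremum is attained.

Suppose that $\phi(\tau)=0$ for some $\tau$. Then there is an exact sequence $0\to F_1\to F\to F_2\to0$ of $H_\tau$-semistable torsion free sheaves of smaller ranks $r_1,r_2$, such that $\delta=\nu(F_1)-\nu(F_2)$ is orthogonal to $H_\tau$. We have
\[
q(F)-q(F_1)-q(F_2)=-\frac{r_1r_2}{hr}(\delta\cdot\ff)(\delta\cdot H)\ge0,
\]
and both assertions follow by induction.

Since $\phi\le0$ somewhere, we may now assume that $r=1$ or that $\phi<0$ everywhere. Then $F$ is $\mu$-stable for $H$, and $F_\eta$ is stable. We may also assume that $q(F)\le0$. Choose $\beta\in\Q\ff$ so that $\xi=\nu(F)-\beta$ is orthogonal to $H$. Then
\[
q(F)=-\ch_2^\beta(F)-\tfrac r2\,\xi\cdot Z.
\]
Write $\|\xi\|^2=-\xi^2$, which is positive definite on $H^\perp$. By (\ref{BG}),
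\[
\|\xi\|^2\le-2\ch_2^\beta(F)/r\le\xi\cdot Z\le\|\xi\|\,\|Z\|.
\]
Therefore $-2\ch_2^\beta(F)/r\le\|Z\|^2$. By (\ref{N}), $F$ is $100^{-m-1}$-small for $\beta$. Since $\ch_2^{-\beta}(F^\vee)\ge\ch_2^\beta(F)$, so is $F^\vee$ for $-\beta$.

Proposition~\ref{prop:section} gives non-zero maps $\oO\to F_\eta$ and $F_\eta\to\oO$. As $F_\eta$ is stable, it follows that $F_\eta\cong\oO$. Hence $F=\mathcal I\otimes\oO(W)$, where $\mathcal I$ is an ideal of finite colength and $W$ is supported on fibers. Now
\[
q(F)=\operatorname{length}(\oO_X/\mathcal I)+\tfrac12(-W^2-W\cdot Z),
\]
and we conclude by Lemma~\ref{lem:line}.
\end{proof}

\section{Semistable sheaves and subspace systems}\label{sec:sub}

\subsection{Extremal sheaves}
We keep the notation of Section~\ref{sec:BG}. For $(r,d)\in\Z\times\Z^{\Gamma_0}$, put
\[
v(r,d)=\Big(r,\ \sum d_pD_p,\ -\frac12Z\cdot\sum d_pD_p\Big)\in H^{2*}(X,\Q).
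\]
This is an injective homomorphism. By Lemma~\ref{lem:line}, $\ch\oO(D_J)=v(1,1_J)$ for closed $J$, where $1_J$ is the indicator function of $J$.

\begin{prop}\label{prop:ext}
Every sheaf $F$ in $\fM_X(v(r,d))$ is an iterated extension of line bundles $\oO(D_J)$ with $J$ closed.
\end{prop}
\begin{proof}
Call a non-zero torsion free sheaf $G$ \emph{extremal} if $G_\eta$ is semistable of degree zero and $q(G)=0$. Since $q(F)=0$, Theorem~\ref{thm:BG} shows that $F$ is extremal.

For extremal $G$, let $k=k(G)$ be the largest integer with $H^0(G(-k\ff))\ne0$. It exists by Theorem~\ref{thm:BG}. Let $G_1$ be the saturation of a subsheaf $\oO(k\ff)\subset G$. Its generic fiber has degree zero. The function $q$ is additive on sheaves with $c_1\cdot\ff=0$, so Theorem~\ref{thm:BG} shows that $G_1$ is extremal and that $G/G_1$ is extremal or zero. By the first assertion of Lemma~\ref{lem:coh} and the maximality of $k$, we have $G_1\cong\oO(D_J+k\ff)$. The vanishing of $H^1(\oO(D_J-\ff))$ then gives $k(G/G_1)\le k$.

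Thus $F$ has a filtration with quotients $\oO(D_{J(i)}+k_i\ff)$, where $k_1\ge\dots\ge k_r$ and the first quotient is a subsheaf. Comparing $c_1$, we find $\sum k_i=0$ and $0\le d_p\le r$. Semistability gives $k_1h\le\mu(F)\le w<h$. Hence $k_1\le0$, and all $k_i$ vanish.
\end{proof}

\subsection{Subspace systems}
A \emph{$\Gamma$-system} is a finite dimensional vector space $V$ with subspaces $V_p$, $p\in\Gamma_0$, such that $V_p\subset V_{p'}$ for each arrow $p\to p'$. For a subspace $V'\ne0$, we put
\[
w(V')=\sum_pw_p\dim(V'\cap V_p),\qquad \mu(V')=w(V')/\dim V'.
\]
The system is (semi)stable if $\mu(V')<(\le)\,\mu(V)$ for all $0\ne V'\subsetneq V$. A family of systems is a finitely generated projective $\Lambda$-module with nested direct summands $V_p$. Let $\fM_\Gamma(r,d)$ be the stack of semistable systems with $\dim V=r$ and $\dim V_p=d_p$.

For a family of systems $V$ and a family of vector bundles $\fF$, we define
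\begin{align*}
\Phi(V)&=V\otimes\oO_X+\sum_pV_p\otimes\oO(D_{J_p})\ \subset\ V\otimes\oO(D),\\
\Psi(\fF)&=\big(H^0(\fF),\ \{H^0(\fF(-D_{J_p}))\}_{p\in\Gamma_0}\big).
\end{align*}

\begin{lem}\label{lem:equiv}
The functors $\Phi$ and $\Psi$ are inverse equivalences between families of $\Gamma$-systems and families of sheaves whose fibers are iterated extensions of the $\oO(D_J)$, $J$ closed. A system of dimension $(r,d)$ gives a bundle with Chern character $v(r,d)$.
\end{lem}
\begin{proof}
Near the node corresponding to an arrow $p\to p'$, we have
\[
\Phi(V)=V_p\otimes\oO(D_p+D_{p'})+V_{p'}\otimes\oO(D_{p'})+V\otimes\oO_X.
\]
Near a point of $D_p$ lying on no other $D_{p'}$, we have $\Phi(V)=V_p\otimes\oO(D_p)+V\otimes\oO_X$. By splitting the flag $V_p\subset V_{p'}\subset V$, we see that $\Phi(V)$ is locally projective and that $\Phi$ commutes with base change. We also see that $\Phi$ is exact on sequences of systems which are exact on $V$ and on each $V_p$.

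First let $\Lambda=\C$. One dimensional systems correspond to closed sets $J$, and $\Phi$ sends them to $\oO(D_J)$. Every system is an iterated extension of these. So $\Phi(V)$ is an extension of the stated kind, with the stated Chern character. By Lemma~\ref{lem:coh}, $\Psi$ is exact on such extensions and sends $\oO(D_J)$ back to the system of $J$. There is a natural map $V\to\Psi\Phi(V)$. The evaluation map $H^0(\fF)\otimes\oO(D)\to\fF(D)$ restricts to a natural map $\Phi\Psi(\fF)\to\fF$. Both are isomorphisms, by induction on the rank.

Now let $\Lambda$ be any test algebra. A family $\fF$ as in the statement is locally projective. For $L=\oO$ or $\oO(-D_{J_p})$, the cohomology of $\fF\otimes L$ is computed, compatibly with base change, by a complex $K^0\to K^1\to K^2$ of finitely generated projective modules. The proof in~\cite[\S5]{Mum} applies to all test algebras. Near a given closed point, we may assume that the differentials vanish on the fiber. Then $K^1=0$ there, by Lemma~\ref{lem:coh}. So $H^0(\fF\otimes L)$ is projective and commutes with base change, and $\Psi(\fF)$ is a family of systems. The two natural maps are isomorphisms on fibers, hence isomorphisms.
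\end{proof}

\begin{lem}\label{lem:stab}
A system $V$ is (semi)stable if and only if $\Phi(V)$ is $\mu$-(semi)stable.
\end{lem}
\begin{proof}
A subspace $V'$, with its subspaces $V'\cap V_p$, gives a subsheaf of slope $\mu(V')$. Conversely, let $F'\subset\Phi(V)$ be a non-zero proper saturated subsheaf. It is enough to find $V'$ with $\dim V'=\rk F'$ and $\mu(F')\le\mu(V')$.

Put $G=F'\cap(V\otimes\oO_X)$ and $G''=(V\otimes\oO_X)/G$. The sheaf $G''$ is torsion free. For $\sigma$ marked $p$, let $\delta_\sigma$ be the dimension of the intersection of $V_p$ with the fiber of $G$ at the generic point of $C_\sigma$. The local description of $\Phi$ gives
\[
c_1(F')=-c_1(G'')+\sum_{\sigma\ \rm marked}\delta_\sigma C_\sigma.
\]
Choose a point $z$ on a smooth fiber $X_t$ at which $G''$ is locally free, and put $V'=G|_z\subset V$. Let $\rho$ be the generic rank of $V'\otimes\oO_X\to G''$. At the generic point of $C_\sigma$ this map has rank at most $\rho$, so
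\[
\delta_\sigma\le\dim(V'\cap V_p)+\rho.
\]

Take $\rho$ vectors of $V'$ which are generically independent in $G''$, and complete them by vectors of $V$ to a generic basis. Their wedge product is a section of $\det G''$ vanishing to order at least $\rho$ at $z$. Write its divisor as $jX_t+A$, where $A$ does not contain $X_t$. Then $\rho\le j+A\cdot\ff$. Since $\fs$ is nef and $N\ge h$,
\[
c_1(G'')\cdot H\ge jh+NA\cdot\ff\ge h\rho.
\]
Therefore $c_1(F')\cdot H\le w(V')-(h-w)\rho\le w(V')$.
\end{proof}

\begin{thm}\label{thm:system}
For all $(r,d)$ with $r>0$, the functor $\Phi$ gives an equivalence $\fM_\Gamma(r,d)\cong\fM_X(v(r,d))$ which matches stable systems with $\mu$-stable bundles. Moreover, for any system $V$ of dimension $(r,d)$,
\begin{equation}\label{chi}
\frac{\chi(\Phi(V))}{r}=\chi(\oO_X)-(m-2)\mu(V)+\sum_p(o_p-1)\frac{d_p}{r}.
\end{equation}
\end{thm}
\begin{proof}
The first assertion follows from Proposition~\ref{prop:ext} and Lemmas~\ref{lem:equiv}, \ref{lem:stab}. For closed $J$, counting vertices and edges gives $\chi(\oO_{D_J})=\sum_{p\in J}(1-o_p)$. By Riemann--Roch and adjunction,
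\[
\chi(\oO(D_J))=\chi(\oO_X)-K_X\cdot D_J-\chi(\oO_{D_J}).
\]
Since $K_X\cdot D_J=(m-2)H\cdot D_J$, the formula (\ref{chi}) follows by additivity.
\end{proof}

\section{Moduli spaces of quiver representations}\label{sec:quiver}

\subsection{Reduction to a single sink}
A \emph{rooted quiver} is a quiver with relations as in Theorem~\ref{intro:univ}, with a distinguished sink $0$ and positive integer weights $w_u$ at the other vertices. For a representation $M$ with $M_0\ne0$ and a subrepresentation $M'$, we put
\[
w(M')=\sum_{u\ne0}w_u\dim M'_u,\qquad \Theta(M')=w(M')-\frac{w(M)}{\dim M_0}\dim M'_0.
\]
We call $M$ $w$-(semi)stable if $\Theta(M')<(\le)\,0$ for all $0\ne M'\subsetneq M$.

Given $(Q,I,\theta)$, we construct a rooted quiver $Q^+$. We add to $Q$ a sink $0$ and, for each $u\in Q_0$, a vertex $\bar u$ and arrows $u\to\bar u\to0$. The relations are generated by $I$. Put $T=\max|\theta_u|$, and choose integers
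\[
L>2T\dim\Q Q,\qquad L'>|Q_0|(L+T).
\]
The weights are $w_u=L+\theta_u$ and $w_{\bar u}=L'-L$. A representation of $Q^+$ consists of a representation $M$ of $(Q,I)$ and maps $M_u\to U_u\to U$. Let $M^+$ be the one with $U_u=M_u$ and $U=\bigoplus_uM_u$.

\begin{lem}\label{lem:root}
For each $\gamma\ne0$, the functor $M\mapsto M^+$ identifies $\fM_Q(\gamma)$ with the stack of $w$-semistable representations of $Q^+$ of dimension vector $(\gamma,\gamma,\sum_u\gamma_u)$. It matches stable with $w$-stable representations.
\end{lem}
\begin{proof}
Let $\mu$ be the slope of $\gamma$, so that $|\mu|\le T$. For this dimension vector, a subrepresentation $(M',U'_u,U')$ has
\[
\Theta=L'\Big(\sum\dim U'_u-\dim U'\Big)+L\Big(\dim M'-\sum\dim U'_u\Big)+\theta(M')-\mu\dim U'.
\]
Suppose that the representation is $w$-semistable. The components of a non-zero vector in the kernel of $\bigoplus U_u\to U$ would generate a subrepresentation with $\Theta\ge L'-|Q_0|(L+T)>0$. So this map is bijective. A non-zero vector in the kernel of $M_u\to U_u$ would generate a subrepresentation with $\Theta\ge L-2T\dim\Q Q>0$. So these maps are bijective as well. The same then holds in families, and every $w$-semistable family has the form $M^+$.

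A subrepresentation of $M^+$ satisfies $M'\subset\bigoplus U'_u\subset U'$. Hence
\[
\Theta\le\theta(M')-\mu\dim M'-(L-T)(\dim U'-\dim M'),
\]
with equality for the subrepresentation $M'^+$. This matches the stability conditions.
\end{proof}

\subsection{Reduction to subspace systems}\label{subsec:frame}
In this subsection $(Q,I)$ is a rooted quiver. Let $E_u$ be the dual of the $\Q$-vector space of paths from $u$ to $0$ modulo $I$. These spaces form a representation $E$ with $E_0=\Q$. For a representation $M$ with $U=M_0$, there is a unique morphism $M\to U\otimes E$ which is the identity at $0$. If $M$ is $w$-semistable this morphism is injective, since its kernel vanishes at $0$.

So $w$-semistable families are families of subrepresentations $M\subset U\otimes E$, with $M_0=U$ and each $M_u$ a direct summand. For $U'\subset U$, the largest subrepresentation with $M'_0=U'$ is
\[
M(U')=M\cap(U'\otimes E).
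\]
It is enough to test $w$-(semi)stability on these, for $0\ne U'\subsetneq U$.

Put $W=\Q^3\oplus\bigoplus_uE_u$ and $c=\dim W$. Let $Q_1'$ be the set of arrows not ending at $0$. For $a\colon u\to u'$ in $Q_1'$, put
\[
G_a=\{x-a(x):x\in E_u\}\subset E_u\oplus E_{u'}.
\]
Choose vectors $e_0,\dots,e_c$ spanning $W$ with $\sum e_i=0$, and put $W_i=\Q e_i$.

Every subspace of $W$ is obtained from $W_0,\dots,W_c$ by finitely many sums and intersections. Indeed, since $c\ge3$, von Staudt's constructions give all rational points on the coordinate lines of $\PP(W)$. Every rational point is an intersection of hyperplanes spanned by such points. So we can choose distinct subspaces $W_0,\dots,W_l$, including all $E_u$ and $G_a$, such that each $W_j$ with $j>c$ is the sum or the intersection of two earlier ones.

We define a quiver $\Gamma$ whose vertices are the $W_j$, the vertices $u\ne0$ of $Q$, and the arrows $a\in Q_1'$. Its arrows are:
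\begin{itemize}
\item for each $j>c$, the two inclusions given by the expression of $W_j$ as a sum or an intersection;
\item $u\to E_u$ for each $u\neq0$;
\item $G_a\to a$, $u\to a$ and $u'\to a$ for each $a\colon u\to u'$ in $Q_1'$.
\end{itemize}
It has no oriented cycles. A subrepresentation $M\subset U\otimes E$ with $M_0=U$ gives a $\Gamma$-system $V(M)$:
\[
V=U\otimes W,\quad V_{W_j}=U\otimes W_j,\quad V_u=M_u,\quad V_a=M_{u'}\oplus(U\otimes G_a).
\]
Here the inclusion $V_u\subset V_a$ is equivalent to $a(M_u)\subset M_{u'}$. The dimension $(r,d)$ of $V(M)$ is an injective linear function of the dimension vector $\gamma$ of $M$. We use the same formula to define $(r,d)$ for all $\gamma$.

Fix an integer $K>|Q_1|$. We give the vertex $u$ of $\Gamma$ the weight $Kw_u$ minus the number of arrows of $Q$ ending at $u$. We give weight $1$ to each $a$, and to each $W_j$ with $j>c$. Let $C$ be the sum of all these weights. Finally we give $W_0,\dots,W_c$ a common weight $\lambda>Cc^2$.

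\begin{lem}\label{lem:frame}
For each $\gamma$ with $\gamma_0>0$, the functor $M\mapsto V(M)$ identifies the stack of $w$-semistable representations of dimension vector $\gamma$ with $\fM_\Gamma(r,d)$. It matches $w$-stable representations with stable systems.
\end{lem}
\begin{proof}
Let $V$ be a semistable system of dimension $(r,d)$. Then
\[
\mu(V)\le\lambda\frac{c+1}{c}+C<\lambda\frac{c}{c-1}.
\]
Suppose that $j\le c$ non-zero vectors, taken from $j$ of the spaces $V_{W_0},\dots,V_{W_c}$, sum to zero. Their span has slope at least $\lambda j/(j-1)$, a contradiction. So $V$ is the direct sum of any $c$ of these spaces, and the same holds in families.

Let $U$ be the kernel of $\bigoplus_{i=0}^cV_{W_i}\to V$. It projects isomorphically to each summand. This identifies $V$ with $U\otimes W$ and $V_{W_i}$ with $U\otimes W_i$. By induction, $V_{W_j}=U\otimes W_j$ for all $j$, since these are direct summands of the same rank and one contains the other. In the same way $V_a=V_{u'}\oplus(U\otimes G_a)$. Thus $V=V(M)$ for a canonically determined $M$.

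It remains to compare stability. For $V=V(M)$, put $\vartheta(V')=w(V')-\mu(V)\dim V'$. For $U'\subset U$, we have
\[
\dim(V_a\cap(U'\otimes W))=\dim M(U')_{u'}+\dim U'\dim E_u.
\]
Our choice of weights therefore gives
\begin{equation}\label{theta1}
\vartheta(U'\otimes W)=K\,\Theta(M(U')).
\end{equation}

For an arbitrary subspace $V'$, write $V'\cap V_{W_i}=U_i'\otimes e_i$ for $0\le i\le c$, and put $U'=\bigcap U_i'$. The space $V'$ contains $V^{(i)}=\bigoplus_{j\ne i}U_j'\otimes e_j$. The codimensions of the $V^{(i)}$ in $V'$ add up to
\[
\delta=(c+1)\dim V'-c\sum\dim U_i'\ge0.
\]
A vector $\sum x_j\otimes e_j$ lies in all $V^{(i)}$ exactly when $x_j-x_i\in U_j'$ for all $i,j$. In that case $x_j-x_i=(x_k-x_i)-(x_k-x_j)$ lies in $U_k'$ for every $k$. So $\bigcap V^{(i)}=U'\otimes W$, and this space has codimension at most $\delta$ in $V'$.

The vertices $W_0,\dots,W_c$ contribute $-\lambda\delta/c$ to $\vartheta(V')$, and zero to $\vartheta(U'\otimes W)$. The contribution of the other vertices increases by at most $C\delta$ when we pass from $U'\otimes W$ to $V'$. Hence
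\begin{equation}\label{theta2}
\vartheta(V')\le\vartheta(U'\otimes W)-(\lambda/c-C)\delta.
\end{equation}
Since $\delta=0$ implies $V'=U'\otimes W$, the lemma follows from (\ref{theta1}) and (\ref{theta2}).
\end{proof}

\subsection{The universality theorem}
\begin{thm}\label{thm:univ}
For any $(Q,I,\theta)$, there exist $(X,H)$, an additive functor $M\mapsto F(M)$ from representations to vector bundles on $X$, and an injective homomorphism $v$ with the following property.
\begin{enumerate}
\item For each $\gamma\ne0$, the class $v(\gamma)$ has positive rank, and $F$ gives an equivalence $\fM_Q(\gamma)\cong\fM_X(v(\gamma))$ on test algebras. It matches stable representations with $\mu$-stable bundles.
\end{enumerate}
Given $\kappa\in Q_0$ and $\epsilon>0$, we can also arrange the following.
\begin{enumerate}\setcounter{enumi}{1}
\item If $\dim M_\kappa\ge\epsilon\dim M$ and $M$ has a non-zero direct summand $M'$ with $M'_\kappa=0$, then $F(M)$ is not Gieseker semistable.
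\end{enumerate}
\end{thm}
\begin{proof}
Apply Subsection~\ref{subsec:frame} to $Q^+$ to obtain $\Gamma$. Repeating an arrow of $\Gamma$, or multiplying all weights by a positive integer, changes neither the systems nor their stability. We first repeat the arrow $\kappa\to E_\kappa$ until
\begin{equation}\label{repeat}
(o_\kappa-1)\,\epsilon/c>\sum_{p\ne\kappa}|o_p-1|.
\end{equation}
We then rescale the weights so that (\ref{weights}) holds. Let $(X,H)$ be the surface of Section~\ref{sec:BG}, and put $F(M)=\Phi(V(M^+))$. Part (1) follows from Theorem~\ref{thm:system} and Lemmas~\ref{lem:root}, \ref{lem:frame}.

For (2), suppose that $F(M)$ is Gieseker semistable. Its direct summand $F(M')$ has the same reduced Hilbert polynomial. By (\ref{chi}), the sum $\sum_p(o_p-1)d_p/r$ is then the same for $M$ and $M'$. All ratios $d_p/r$ lie in $[0,1]$. The ratio $d_\kappa/r$ is at least $\epsilon/c$ for $M$, and is zero for $M'$. This contradicts (\ref{repeat}).
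\end{proof}

\section{Undecidability of the existence problem}\label{sec:undec}

\subsection{Products of quivers}
The product of quivers $Q^i$ with weights $\theta^i$ has vertex set $\prod Q^i_0$. An arrow consists of an arrow of one factor and a vertex of each of the others. The weight of a vertex is the sum of the weights of its coordinates. The restrictions of a representation to the copies of $Q^i$ are called its \emph{$Q^i$-slices}.

A \emph{twisted morphism} of representations is a collection of linear maps which becomes a morphism after applying, to its source, an automorphism of the path algebra fixing the vertices. Such an automorphism does not change subrepresentations. So twisted morphisms preserve HN filtrations, indexed by slope.

\begin{lem}\label{lem:product}
Let $M$ be a semistable representation of $Q^1\times Q^2$ with dimension vector $\gamma^1\otimes\gamma^2$. Suppose that each arrow of $Q^2$ acts as a twisted morphism between $Q^1$-slices. Then all non-zero $Q^1$-slices are semistable.
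\end{lem}
\begin{proof}
After subtracting rational constants from $\theta^1$ and $\theta^2$, we may assume that $\gamma^1$ and $\gamma^2$ have slope zero. The HN filtrations of the slices form a filtration of $M$ by subrepresentations $M^{\ge s}$. Let $M^s$ be its graded pieces, and let $M^s_u$ be the slice of $M^s$ over $u\in Q_0^2$. Then
\[
\theta(M^s)=s\dim M^s+\sum_u\theta^2_u\dim M^s_u,\qquad \sum_ss\dim M^s_u=0.
\]
Hence $\sum_ss\,\theta(M^s)=\sum_ss^2\dim M^s$. On the other hand, $\theta(M^{\ge s})\le0$ and $\theta(M)=0$. Summation by parts gives $\sum_ss\,\theta(M^s)\le0$. So $M^s=0$ for $s\ne0$.
\end{proof}

Let $\mathrm{Kr}$ be the Kronecker quiver $p_0,p_1\colon1\to0$, with weights $1$ and $0$ at the source and the target. We recall Kronecker's classification (cf.~\cite[VIII.7]{ARS}). An indecomposable representation is preinjective, regular or preprojective, according as the dimension of the source minus that of the target is $1$, $0$ or $-1$. The preprojective $P_l$, $l\ge0$, has bases $r_1,\dots,r_l$ and $u_0,\dots,u_l$, and its two arrows are
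\[
r_j\mapsto u_j,\qquad r_j\mapsto u_{j-1}.
\]
It has only scalar endomorphisms. An HN filtration lists first the preinjective summands, then the regular ones, and then the $P_l$ with $l$ decreasing.

A semistable representation of slope $1/2$ is a sum of regular ones. It decomposes functorially according to the eigenvalue $p_1/p_0\in\PP^1$. The map $p_0$ is bijective on the parts with finite eigenvalue, and $p_1$ is bijective on the part with eigenvalue $\infty$.

\subsection{Construction of the quiver}
Let $\Omega$ be as in Theorem~\ref{intro:main}. By the Davis--Putnam--Robinson--Matiyasevich theorem~\cite{Mat}, every recursively enumerable set of integers is a projection of the set of integer zeros of a polynomial. So there are $f_1,\dots,f_l\in\Z[y_1,\dots,y_k]$ such that
\begin{equation}\label{dioph}
n\in\Omega\iff f_1=\dots=f_l=0\ \text{ has a solution }y\in\Z^k\text{ with }y_1=2^n.
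\end{equation}
By introducing copies of the variables, we may assume that each $f_j$ has degree at most one in each variable. We define
\[
Q=Q^{\rm in}\times Q^{\rm walk}\times\mathrm{Kr}^{k+2}.
\]
The copies of $\mathrm{Kr}$ are labelled by the coordinates $c_1,c_2,y_1,\dots,y_k$ of $\mathbb Y=(\PP^1)^{k+2}$.

The quiver $Q^{\rm in}$ reads $n$ from the dimension vector. Its arrows are, for $i=1,2$,
\[
R\xrightarrow{a_i}A_i\xrightarrow{e_i}U,\qquad B_i\xrightarrow{b_i}A_i,\qquad B_i\xrightarrow{z_i}U.
\]
Its weights, and a dimension vector $\gamma^{\rm in}(n)$ of slope $-1/(6n+3)$, are as follows.
\[
\begin{array}{c|cccc}
 & U & R & A_i & B_i\\ \hline
\text{weight} & -3 & 3 & -1 & 1\\
\gamma^{\rm in}(n) & n+1 & n & n & n+1
\end{array}
\]

The quiver $Q^{\rm walk}$ has a sink $O$ of weight $0$ and sources $T,S_1,S_2,S_3$ of weight $1$. There is one arrow from each $S_i$ to $O$. From $T$ to $O$ there are arrows $\tau$, $\tau'$ and $\tau_\xi$, where $\xi$ runs over zero and the standard basis vectors of $\Z^k$ and their negatives. Let $\gamma^{\rm walk}$ be $3$ at $O,T$ and $1$ at each $S_i$. We put
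\[
\gamma(n)=\gamma^{\rm in}(n)\otimes\gamma^{\rm walk}\otimes(1,1)^{\otimes(k+2)}.
\]
This is an affine linear function of $n$.

To each arrow $a$ of $Q^{\rm in}$ or $Q^{\rm walk}$ we attach an automorphism $g_a$ of $\mathbb Y$. The automorphism $g=g_{a_2}$ divides $c_1$ and $c_2$ by $2$. The automorphism $g_{\tau_\xi}$ adds $\xi$ to $y$. All others are the identity. We impose the following relations, wherever they make sense.
\begin{itemize}
\item[(R1)] Arrows from different factors commute, with one modification. If $g_a$ acts on a coordinate by $x\mapsto\lambda x+\lambda'$, then for that copy of $\mathrm{Kr}$ the relations are $p_0a=ap_0$ and $p_1a=a(\lambda p_1+\lambda'p_0)$.
\item[(R2)] For the copy labelled $c_i$, we have $p_0e_ib_i=(p_1-p_0)z_i$.
\item[(R3)] Over the vertex $S_1$, we have $p_1=0$ for each copy labelled $y_j$.
\item[(R4)] Over the vertex $S_2$, the polynomials $c_1-y_1c_2,f_1,\dots,f_l$ vanish. Here a polynomial is homogenized to degree one in each pair $p_0,p_1$, and is read as a combination of paths from $(1,\dots,1)$ to $(0,\dots,0)$.
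\end{itemize}

\subsection{Stable representations from solutions}
\begin{prop}\label{prop:yes}
If $n\in\Omega$, there is a stable representation of dimension vector $j\gamma(n)$ for some $j\ge1$.
\end{prop}
\begin{proof}
We first define a representation $G$ of $Q^{\rm in}$, with diagonal operators $c_1,c_2$ on its spaces. Let $G_U=G_{B_i}$ have basis $u_0,\dots,u_n$, and let $G_R$ have basis $r_1,\dots,r_n$. The eigenvalues of $(c_1,c_2)$ on $u_j$ and $r_j$ are $(2^j,2^{j-n})$. Put
\[
G_{A_1}=\langle u_1,\dots,u_n\rangle,\qquad G_{A_2}=\langle u_0,\dots,u_{n-1}\rangle.
\]
Let $e_i$ be the inclusion, and put
\[
a_1r_j=u_j,\qquad a_2r_j=u_{j-1},\qquad z_i=1,\qquad b_i=c_i-1.
\]
A non-zero subrepresentation $G'$ satisfies $\dim G'_{B_i}\le\dim G'_U$, $\dim G'_{A_i}\ge\dim G'_R$ and $\dim G'_R<\dim G'_U$. So $\theta(G')\le-1=\theta(G)$, and $G$ is stable.

Next let $y^*$ be a solution as in (\ref{dioph}). For large $j$, there is a closed walk $(y^{(i)})_{i\in\Z/3j}$ in $\Z^k$, with steps among the vectors $\xi$, which has the following property. The index set splits into three sets of size $j$, such that $y^{(i)}=0$ on the first and $y^{(i)}=y^*$ on the second. Indeed, the walk may stand still.

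We define a representation $N$ of $Q^{\rm walk}$. Let $N_O=N_T$ have basis $\varepsilon_i$, $i\in\Z/3j$, on which $y$ acts with eigenvalue $y^{(i)}$. The spaces $N_{S_1},N_{S_2},N_{S_3}$ are the coordinate subspaces of the three sets. Let $\tau=1$, and let $\tau'$ be diagonal with distinct eigenvalues. Put $\tau_\xi\varepsilon_i=\varepsilon_{i+1}$ if $y^{(i+1)}-y^{(i)}=\xi$, and $\tau_\xi\varepsilon_i=0$ otherwise.

A subrepresentation $N'$ has $\dim N'_T\le\dim N'_O$ and $\sum_i\dim N'_{S_i}\le\dim N'_O$. So its slope is at most that of $N$. If the slopes agree, then both inequalities are equalities, and $N'_O$ is invariant under $\tau'$ and under the cyclic shift $\sum\tau_\xi$. Hence $N$ is stable.

Now let $M$ have the space $G_u\otimes N_{u'}$ at each vertex over $(u,u')$. In each copy of $\mathrm{Kr}$, let $p_0=1$, and let $p_1$ be the operator $c_i$ or $y_i$ given by the label. The relations (R1)--(R3) hold by construction. The relation (R4) holds because $c_1=2^nc_2$ on $G$ and $y=y^*$ on $N_{S_2}$.

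In each direction, all slices of $M$ are semistable of the same slope. The weight of a subrepresentation $M'$ is the sum of the weights of its slices in all directions. So $\mu(M')\le\mu(M)$, with equality only if every non-zero slice of $M'$ has the maximal slope. In that case the Kronecker directions show that $M'$ has the same subspace at all vertices over $(u,u')$. The stability of $G$ shows that this subspace is $G_u\otimes N'_{u'}$ for a subrepresentation $N'\subset N$. The stability of $N$ then gives $M'=M$. Thus $M$ is stable.
\end{proof}

\subsection{Solutions from semistable representations}
Let $n\ge1$, and let $M$ be a semistable representation whose dimension vector is a positive multiple of $\gamma(n)$. By (R1), Lemma~\ref{lem:product} applies to each Kronecker direction. It also applies to the direction $Q^{\rm in}$, since every other arrow commutes with $Q^{\rm in}$ up to a rescaling of $a_2$. So all Kronecker slices are regular, and all $Q^{\rm in}$-slices are semistable.

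The Kronecker directions commute with each other, so we obtain a decomposition by joint eigenvalues
\[
M=\bigoplus_{x\in\mathbb Y}M(x).
\]
The Kronecker arrows preserve $M(x)$. Any other arrow $a$ maps $M(x)$ to $M(g_ax)$.

\begin{lem}\label{lem:input}
Let $N$ be a $Q^{\rm in}$-slice of $M$ over a vertex whose Kronecker coordinates are all $0$. If $N_U(x)\ne0$, then $(c_1(x),c_2(x))=(2^j,2^{j-n})$ for some $0\le j\le n$.
\end{lem}
\begin{proof}
We denote the spaces of $N$ by $U,R,A_i,B_i$, and put $\alpha_i=e_ia_i$. Then $(\alpha_1,\alpha_2)\colon R\to U$ is a Kronecker representation, which we call $\mathsf K$. The map $\alpha_1$ preserves $x$, and $\alpha_2$ sends $R(x)$ to $U(gx)$.

\emph{Step 1: the relation (R2).} Fix $i$, and let $p_0,p_1\colon\widetilde N\to N$ be the arrows from the adjacent slice in the direction $c_i$. They are morphisms up to a rescaling of $a_2$. Both slices split into the direct summands $c_i\ne\infty$ and $c_i=\infty$. Let $\pi\colon\widetilde N\to N$ be $p_0$ on the first summand and $p_1$ on the second. It is bijective, and it identifies the HN filtrations of the underlying Kronecker representations. Hence the commuting operators
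\[
\lambda_i=p_0\pi^{-1},\qquad \lambda_i'=(p_1-p_0)\pi^{-1}
\]
preserve the HN filtration of $\mathsf K$. They commute with $e_i,b_i,z_i$, and (R2) reads $\lambda_ie_ib_i=\lambda_i'z_i$. On each of the two summands, one of $\lambda_i,\lambda_i'$ is invertible. So there is a map $\zeta_i\colon B_i\to U$ with
\begin{equation}\label{zeta}
z_i=\lambda_i\zeta_i,\qquad e_ib_i=\lambda_i'\zeta_i.
\end{equation}

Since $N$ is semistable of negative slope, every non-zero subrepresentation has $\theta<0$. A non-zero vector in $\ker\zeta_i$, together with its image under $b_i$, would span a subrepresentation with $\theta\ge0$. Hence $\zeta_i$ is bijective. By (\ref{zeta}), each step $(R',U')$ of the HN filtration of $\mathsf K$ extends to a subrepresentation $N'\subset N$, with
\[
A_i'=e_i^{-1}(U'),\qquad B_i'=\zeta_i^{-1}(U').
\]

\emph{Step 2: $\mathsf K$ is preprojective.} Let $(R',U')$ be the sum of the preinjective and regular summands of $\mathsf K$, so that $\dim R'\ge\dim U'$. Put $N''=N/N'$. The maps $\alpha_i$ are injective on $R''$, so $\dim A_i''\ge\dim R''$. Also $\dim B_i''=\dim U''$. Therefore
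\[
\theta(N'')\le\dim R''-\dim U''\le\dim R-\dim U=\theta(N).
\]
So $\theta(N')\ge0$, and $N'=0$. Thus $\mathsf K$ is preprojective and $\alpha_i$ is injective. Since $\dim A_i=\dim R$, the map $a_i$ is bijective and $\im e_i=\im\alpha_i$.

\emph{Step 3: $\mathsf K$ is a sum of copies of $P_n$.} Let $l$ be the largest integer such that $P_l$ is a summand of $\mathsf K$. The first step of the HN filtration is a sum of copies of $P_l$. The maps $\alpha_i$ are injective on the quotient, so the corresponding $N'$ has $\dim A_i'=\dim R'$. Hence $N'$ has slope $-1/(6l+3)$, and semistability gives $l\le n$. As $\dim R/\dim U=n/(n+1)$, all summands are $P_n$.

\emph{Step 4: the eigenvalues.} The operator $\lambda_i'$ is invertible on $U(x)$ unless $c_i(x)=1$. By (\ref{zeta}) and Step 2,
\begin{equation}\label{ends}
U(x)\subset\im\alpha_i\qquad\text{unless }c_i(x)=1.
\end{equation}
By Step 3, $\mathsf K\cong P_n\otimes\Hom(P_n,\mathsf K)$. An element of $\Hom(P_n,\mathsf K)$ is a sequence $r_1,\dots,r_n\in R$ with $\alpha_1r_j=\alpha_2r_{j+1}$ for $1\le j<n$. Taking the component of $r_j$ in $R(g^{-j}x)$ gives another such sequence. So $\Hom(P_n,\mathsf K)$ has a basis of sequences, each satisfying $r_j\in R(g^{-j}x)$ for some $x$.

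For such a sequence, put $u_0=\alpha_2r_1$ and $u_j=\alpha_1r_j$, so that $u_j\in U(g^{-j}x)$. As the sequence varies, these vectors form a basis of $U$. We have $u_0\notin\im\alpha_1$ and $u_n\notin\im\alpha_2$. By (\ref{ends}), $c_1(x)=1$ and $c_2(g^{-n}x)=1$. So $(c_1,c_2)=(2^j,2^{j-n})$ at the point $g^{-j}x$.
\end{proof}

Let $\kappa$ be the vertex $(U,S_2,0,\dots,0)$ of $Q$.

\begin{prop}\label{prop:no}
If $n\notin\Omega$, then $M$ has a non-zero direct summand $M'$ with $M'_\kappa=0$.
\end{prop}
\begin{proof}
Let $M'$ be the sum of the $M(x)$ with $y(x)\in\Z^k$. This condition is invariant under all $g_a$, so $M'$ is a direct summand. By (R3), it contains all the spaces over $S_1$. Hence $M'\ne0$.

Suppose that $M'_\kappa(x)\ne0$. By Lemma~\ref{lem:input}, all coordinates of $x$ are finite and $c_1(x)=2^nc_2(x)\ne0$. By (R4), the polynomials $c_1-y_1c_2$ and $f_j$ vanish at the commuting operators $p_1p_0^{-1}$ on $M'_\kappa(x)$, hence at $x$. So $y(x)$ is a solution as in (\ref{dioph}), and $n\in\Omega$.
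\end{proof}

\subsection{Proof of the main theorem}\label{subsec:end}
\begin{proof}[Proof of Theorem~\ref{intro:main}]
The $\kappa$-coordinate of $\gamma(n)$, divided by the total dimension, is
\[
\frac{n+1}{6n+3}\cdot\frac19\cdot2^{-k-2}\ \ge\ \epsilon:=\frac{2^{-k-2}}{54}.
\]
We apply Theorem~\ref{thm:univ} to $Q$, $\kappa$ and $\epsilon$, none of which depends on $n$. The class $v_n=v(\gamma(n))$ has positive rank and is affine linear in $n$. If $n\in\Omega$, Proposition~\ref{prop:yes} gives a $\mu$-stable bundle with Chern character $jv_n$.

Let $n\notin\Omega$, and suppose that a Gieseker semistable sheaf has Chern character $jv_n$ with $j\in\Q_{>0}$. Taking a direct sum of copies, we may assume that $j$ is an integer. The sheaf is $\mu$-semistable, so it is $F(M)$ for a semistable $M$ of dimension vector $j\gamma(n)$. This contradicts Proposition~\ref{prop:no} and Theorem~\ref{thm:univ} (2).
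\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:cor}]
Take $\Omega$ recursively enumerable but not recursive. The pair $(\nu,\Delta)$ of $v_n$ is computable from $n$, so the assertions on algorithms follow from Theorem~\ref{intro:main}. For given $j$ and $n$, the existence of a stable representation of dimension vector $j\gamma(n)$ is a first order statement over $\C$ with rational coefficients. It is decidable by elimination theory. So a computable bound for the least $j$ would make $\Omega$ recursive.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Finitely presented algebras}\label{subsec:alg}
We prove Corollary~\ref{intro:alg}. After adding generators, we may write $B=\Q\langle x_1,\dots,x_k\rangle/(\rho_1,\dots,\rho_l)$ with $\deg\rho_j\le2$. Let $Q$ have vertices $2,1,0$ with weights $1,0,-1$. It has arrows $z,x_1,\dots,x_k$ from $2$ to $1$, and arrows with the same names from $1$ to $0$. The relations are $zx_i=x_iz$, together with the $\rho_j$ homogenized to degree two by $z$.

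For the dimension vector $(n,n,n)$, consider the open locus where both arrows $z$ are invertible. It is the stack of $n$-dimensional $B_\C$-modules. On this locus, a subrepresentation has dimensions $d_2\le d_1\le d_0$ and weight $d_2-d_0\le0$. The weight is zero exactly for $B_\C$-submodules. So these representations are semistable, and they are stable exactly when the module is simple. We apply Theorem~\ref{thm:univ}, with $v=v(1,1,1)$.

Let $F$ correspond to a character of $B_\C$, and let $(\Lambda,\mathfrak n)$ be a finite dimensional local algebra. By Theorem~\ref{thm:univ}, the deformations of $F$ over $\Lambda$ are the homomorphisms $B_\C^{\rm op}\to\Lambda$ lifting the character, modulo conjugation by $1+\mathfrak n$. The map from homomorphisms to conjugacy classes is formally smooth, since units lift along surjections. It is bijective for commutative $\Lambda$. So the completion of $B_\C^{\rm op}$ is a pro-representable hull, as claimed.

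\subsection{Projective schemes}
Let $Y$ be a projective scheme over $\Q$. After a Veronese embedding, it is cut out by quadrics in $\PP^k$. Take the same weighted quiver, with arrows $x_0,\dots,x_k$. Impose the relations $x_ix_j=x_jx_i$ and the equations of $Y$ (cf.~\cite{Rei}). A representation of dimension vector $(1,1,1)$ is semistable exactly when some arrow is non-zero at each of the two levels, and it is then stable. The moduli space of these representations is $Y_\C$. Hence the whole Gieseker moduli space of sheaves on $X$ with Chern character $v(1,1,1)$ is isomorphic to $Y_\C$ as a scheme, and it consists of $\mu$-stable bundles.

\end{document}
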